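\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\pb}{\bar{\mathfrak{p}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sel}{Sel}
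\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Nonvanishing theorems for quadratic twists on $\GL(n)$]{Nonvanishing theorems of density $1-\eps$\\ for quadratic twists of cusp forms on $\GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq2$ and $\eps>0$. Over suitable imaginary quadratic fields we construct cuspidal representations $\Pi$ of $\GL(n)$, with monodromy containing $\SL_n$, such that $L(\frac12,\Pi\otimes\eta)\neq0$ for a set of quadratic characters $\eta$ of lower density at least $1-\eps$. An Eisenstein congruence modulo a high power of $3$ reduces the problem to Katz's $3$-adic $L$-function. We evaluate that function at a Hecke character whose values generate a very singular order. At such a character, the count of cubic fields alone controls all but a proportion $\eps$ of the twists.
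\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Statement of the main results}

Let $\Pi$ be a unitary cuspidal representation of $\GL_n(\A_K)$, for a number field $K$. Order the quadratic characters $\eta$ of $K$ by the norm of the conductor. The conjectures of Chowla for $n=1$ and of Goldfeld \cite{Gol79} for elliptic curves lead to the following standard expectation.

\begin{conjecture}
Outside a set of $\eta$ of density zero, $L(\frac12,\Pi\otimes\eta)$ vanishes only when the functional equation forces it to.
\end{conjecture}

For $n\geq3$ we know of no result in the literature that gives a positive proportion of nonvanishing quadratic twists for even one $\Pi$ whose monodromy contains $\SL_n$. We construct such representations, in every degree, for which the conjecture holds up to an arbitrarily small proportion of twists.

For an imaginary quadratic field $K$, let $3^{k(K)}$ be the degree of the maximal unramified subextension of its anticyclotomic $\Z_3$-extension.

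\begin{mainthm}\label{thmA}
Let $n\geq2$ and $\eps>0$. Let $K$ be an imaginary quadratic field in which $3$ splits, with $k(K)$ sufficiently large in terms of $n$ and $\eps$. Then there are infinitely many unitary cuspidal representations $\Pi$ of $\GL_n(\A_K)$, no two of them twists of each other, such that:
\begin{enumerate}
\item[(i)] a twist of $\Pi$ is regular algebraic, and the Zariski closure of the image of its $3$-adic Galois representation contains $\SL_n$;
\item[(ii)] the $\eta$ with $L(\frac12,\Pi\otimes\eta)\neq0$ have lower density at least $1-\eps$ among all quadratic characters of $K$.
\end{enumerate}
\end{mainthm}

One may take $K=\Q\bigl(\sqrt{9-2^{3^t+2}}\bigr)$ for any large $t$ (Lemma~\ref{fields}). The theorem rests on a statement about Hecke characters, in which $\cL(\lambda)$ denotes the algebraic part \eqref{katzvalue} of $L(0,\lambda)$.

\begin{mainthm}\label{thmB}
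For $n$, $\eps$ and $K$ as above, there are a Hecke character $\lambda$ of $K$ with $\lambda_\infty(z)=z^n$ and a constant $B$ such that
\[
\ord_3\cL(\lambda|\cdot|^{-j}\eta)\leq B\qquad(0\leq j<n)
\]
for a set of $\eta$ of lower density at least $1-\eps$.
\end{mainthm}

\subsection{Method of proof and outline of the paper}

Congruences modulo $3$ are usually used to show that an $L$-value is a unit. This happens when a Selmer group over $\F_3$ vanishes, and the theorem of Davenport--Heilbronn guarantees that for only half of the twists. To go further we must bound the valuation of an $L$-value that is not a unit, with no information beyond the first moment. We proceed in four steps.

\begin{enumerate}
\item[I.] Fix many auxiliary primes. For most $\eta$, the residual Selmer group is killed by changing the local condition at some set $I$ of them (Section~\ref{sec:count}). The set $I$ depends on $\eta$.
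\item[II.] The determinant of a Selmer complex is a sum over all $I$, and the terms might cancel. We choose $\lambda$ so that its values generate an order $\cO$ for which $\cO/3$ is a truncation of $\F_3[X,Y]$ in high degree. The relevant terms then have distinct leading monomials. With the Iwasawa main conjecture for $K$, this proves Theorem~\ref{thmB} (Section~\ref{sec:hecke}).
\item[III.] On a definite unitary group, the doubling method gives commuting operators $Z_\chi$ of norm at most $1$ on $3$-adic automorphic forms, which detect central values. On the constant function they act by products of $n$ values $\cL(\cdot)$ (Section~\ref{sec:op}).
\item[IV.] We deform the constant function to a form with cuspidal base change, keeping the eigenvalues of all the $Z_\chi$ fixed modulo a high power of $3$ (Section~\ref{sec:deform}).
\end{enumerate}

\subsection{Relation to previous works}

For $n=1$, Soundararajan \cite{Sou00} obtained the proportion $7/8$ for quadratic Dirichlet $L$-functions. For elliptic curves over $\Q$, Goldfeld's conjecture follows from Smith's theorem \cite{Smi25} and the $2$-converse announced in \cite{OA26}; see also \cite{BT26}. For $n=3$, multiple Dirichlet series give infinitely many nonvanishing twists under various hypotheses \cite{CD05,KuL}.

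The use of Eisenstein congruences at $3$ together with the count of cubic fields goes back to James, Kohnen and Vatsal; see \cite{Vat99,KL19}. For $\GL(2)$, the comparison with a product of Katz $p$-adic $L$-functions appears in \cite{Kri16,CGLS}. Congruences with the constant function on definite groups are studied in \cite{MW}. The induction in Step I is that of Mazur and Rubin \cite{MR04}, and tame characters of $p$-power order serve as Iwasawa variables in \cite{KN}. Step III uses the Eisenstein measure and the differential operators of \cite{Eis12,Eis15,EW16,EHLS}. The change of refinement in Step IV is due to Bella\"iche and Chenevier \cite{BC11}. The main new ingredient is the choice of the order in Step II.

\subsection{What is not proved}

We do not reach density one, and $K$ and $\Pi$ depend on $\eps$. The method constructs $\Pi$. It says nothing about a representation given in advance.

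\subsection{Conventions}

We fix embeddings $\Qb\subset\CC$ and $\Qb\subset\CC_3$, and normalize $\ord_3(3)=1$. From now on $K$ is imaginary quadratic of discriminant $d_K$, and $3=\p\pb$, where $\p$ is induced by the embedding. Uniformizers correspond to geometric Frobenius elements. We write $\hat\lambda$ for the $3$-adic Galois character of an algebraic Hecke character $\lambda$. The norm $|\cdot|$ gives the cyclotomic character $\kappa$, with reduction $\omega$ and with $\langle\kappa\rangle=\pm\kappa$ valued in $1+3\Z_3$. A quadratic character also denotes the corresponding Galois module of order $3$.

\section{Selmer groups of quadratic characters}\label{sec:count}

\subsection{The first moment}

\begin{lemma}\label{moment}
Let $\Sigma_0$ be a finite set of finite places containing $\p$ and $\pb$. For $w\in\Sigma_0$, fix a character $\xi_w$ of order at most $2$ and a subset $B_w=-B_w$ of $\rH^1(K_w,\xi_w)$. As $\xi$ runs over the quadratic characters with these components, the average number of nonzero $c\in\rH^1(K,\xi)$ that are unramified outside $\Sigma_0$ and satisfy $c_w\in B_w$ for $w\in\Sigma_0$ is
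\[
\frac13\prod_{w\in\Sigma_0}\frac{\#B_w}{\#\rH^0(K_w,\xi_w)}.
\]
\end{lemma}

\begin{proof}
We use \cite[Theorem 4]{BSW}, which for number fields and these degrees goes back to \cite{DW88}. It counts quadratic, or non-Galois cubic, extensions of $K$ with local specifications, weighted by $1/\#\Aut$ and ordered by the discriminant away from $\Sigma_0$. Their density is a constant, the same in both degrees, times a product of local masses. The mass at $w$ is $\sum1/\#\Aut$ over the allowed algebras. For finite $w\notin\Sigma_0$, each term is also weighted by $(1-\mathrm{N}w^{-1})|\mathrm{disc}|_w$.

Pairs $\pm c\neq0$ correspond to cubic extensions with resolvent character $\xi$. Locally, a symmetric set $B_w$ consists of the classes of $3\#B_w/\#\rH^0(K_w,\xi_w)$ homomorphisms to $S_3$. The corresponding algebras therefore have $\sum1/\#\Aut=\#B_w/(2\#\rH^0)$, against $1/2$ for the quadratic algebra of $\xi_w$.

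Outside $\Sigma_0$ we have $\#\rH^1_{\mathrm{ur}}=\#\rH^0$, and an unramified class gives an algebra with the same discriminant as $\xi_w$. So the two masses agree there. At the complex place their ratio is $(1/6)/(1/2)$. Finally, the weight $1/2$ of a quadratic field cancels against the two classes $\pm c$.
\end{proof}

\subsection{Changing local conditions}\label{sec:change}

Let $\ell_0,\dots,\ell_{s-1}$ be distinct primes, congruent to $1$ modulo $3$ and split in $K$. For $w\mid\ell_i$, put $i(w)=i$, and fix a Frobenius element $\phi_w$ and a generator $\tau_w$ of tame inertia. For a quadratic character $\xi$, set
\[
A=\{w\mid\ell_0\cdots\ell_{s-1}:\xi_w=1\},\qquad A_1=\{w\in A:\bar w\notin A\}.
\]
For $w\in A$, the map $c\mapsto(c(\phi_w),c(\tau_w))$ identifies $\rH^1(K_w,\xi)$ with $\F_3^2$. For each $w\mid3$ and each possible $\xi_w$, fix a subspace $L_w\subset\rH^1(K_w,\xi_w)$ with
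\begin{equation}\label{dims}
\dim L_\p=\dim\rH^0(K_\p,\xi_\p)+1,\qquad\dim L_{\pb}=\dim\rH^0(K_{\pb},\xi_{\pb}).
\end{equation}

For $I\subset A$, let $\Sel(\xi,I)$ consist of the $c\in\rH^1(K,\xi)$ that lie in $L_w$ for $w\mid3$, satisfy $c(\phi_w)=0$ for $w\in I$, and are unramified elsewhere. Let $\Sel^*(\xi,I)\subset\rH^1(K,\xi\omega)$ be the dual Selmer group. We discard $\xi=1,\omega$. The Greenberg--Wiles formula then gives
\begin{equation}\label{GW}
\dim\Sel(\xi,I)=\dim\Sel^*(\xi,I),
\end{equation}
because $\p$ contributes $1$, the complex place $-1$, and all other places $0$.

\begin{proposition}\label{core}
For $\eps>0$ there is $s(\eps)$, independent of $K$ and of the above choices, with the following property. If $s\geq s(\eps)$, then among the $\xi$ with any given components above $3$, those with $\Sel(\xi,I)=0$ for some $I\subset A_1$ have lower density at least $1-\eps$.
\end{proposition}

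\begin{proof}
Fix also the components of $\xi$ above the $\ell_i$, and put $a=\#A_1$. Let $V\subset\rH^1(K,\xi)$ consist of the classes that lie in $L_w$ for $w\mid3$ and are unramified at the other places outside $A_1$. Define $V^*\subset\rH^1(K,\xi\omega)$ in the same way with the $L_w^\perp$. These satisfy \eqref{dims} with $\p$ and $\pb$ exchanged.

Let $\mathcal P\subset(\F_3^2)^{A_1}$ be stable under a sign change in each factor. By Lemma~\ref{moment}, the average number of nonzero elements of $V$ whose localization lies in $\mathcal P$ is $3^{-a}\#\mathcal P$. The same holds for $V^*$.

Taking for $\mathcal P$ the unramified vectors, we see that $\dim\Sel(\xi,\emptyset)>r$ has upper density at most $3^{-r}$. Next, call a class \emph{thin} if $c(\tau_w)\neq0$ for at most $r$ places of $A_1$ and $c(\phi_w)\neq0$ for at most $a/2$ of them. There are at most $(2a+1)^r2^{3a/2}$ thin vectors. So the $\xi$ for which $V$ or $V^*$ has a nonzero thin class have upper density at most
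\[
2(2a+1)^r(2\sqrt2/3)^a.
\]

Suppose that $\xi$ lies in neither exceptional set. Let $I\subset A_1$ satisfy $\#I\leq r$ and $\Sel(\xi,I)\neq0$. By \eqref{GW} we can pick nonzero classes $c\in\Sel(\xi,I)$ and $c^*\in\Sel^*(\xi,I)$. Neither is thin, so some $w\in A_1$ has $c(\phi_w)c^*(\phi_w)\neq0$. In particular $w\notin I$.

By reciprocity against $c^*$, any class that satisfies the conditions of $\Sel(\xi,I)$ away from $w$ is unramified at $w$. Hence $\Sel(\xi,I\cup\{w\})$ is the kernel of evaluation at $\phi_w$ on $\Sel(\xi,I)$, and its dimension is one less. Starting from $I=\emptyset$, we reach zero in at most $r$ steps.

By the count of quadratic fields, the events that $A_1$ contains a place above $\ell_i$ are independent. Each has probability $2q(1-q)>0.4$, where $q=\ell_i/(2\ell_i+2)$. So $a\geq s/3$ with probability tending to $1$ as $s\to\infty$, uniformly in the choices. Now choose first $r$ and then $s$ large.
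\end{proof}

\section{Iwasawa theory of Hecke characters}\label{sec:hecke}

\subsection{The main conjecture}

Fix $\Omega\in\CC^\times$ such that $\Omega\cO_K$ is the lattice of a N\'eron differential on a CM elliptic curve with good reduction above $3$. Let $\psi$ be a Hecke character with $\psi_\infty(z)=z^a\bar z^{-b}$, where $a\geq1$ and $b\geq0$. Suppose that its prime-to-$3$ conductor $\mathfrak f$ is nontrivial. Put
\begin{equation}\label{katzvalue}
\cL(\psi)=\frac{\pi^b\,\Gamma(a)}{\Omega^{a+b}}\cdot\frac{L^{(3)}(s,\psi)}{\gamma(s,\psi_\p)}\bigg|_{s=0}\in\Qb,
\end{equation}
where the Euler factors above $3$ are removed and $\gamma$ is Tate's local factor. Up to a $3$-adic unit, this is the integral of $\hat\psi$ against Katz's measure of tame conductor $\mathfrak f$. See \cite{Kat78}, \cite[Theorem II]{HT93} or \cite{KS25}.

Let $\hat\psi$ take values in a local order $\cO$ over $\Z_3$, with reduction different from $1$ and $\omega$. Let $\Sigma$ be the set of primes dividing $3\mathfrak f$, and consider the Selmer complex \cite{Nek06}
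\[
C(\hat\psi)=\mathrm{Cone}\bigl(\RG(G_{K,\Sigma},\cO(\hat\psi))\to\RG(K_{\pb},\cO(\hat\psi))\bigr)[-1].
\]
It is perfect of Euler characteristic zero, and its formation commutes with change of $\cO$. By duality, its reduction has cohomology only in degrees $1$ and $2$. It is therefore represented by a square matrix in those degrees. The determinant $D(\hat\psi)\in\cO$ is well defined up to a unit.

\begin{theorem}[Main conjecture for $K$]\label{IMC}
We have $\ord_3\cL(\psi)=\ord_3D(\hat\psi)$.
\end{theorem}

This is a specialization of the two-variable main conjecture. That conjecture was proved by Rubin \cite{Rub91}, and for all primes and all finite order characters by Johnson-Leung and Kings \cite{JLK}. For the passage from elliptic units to Katz's measure, see \cite[Chapter III]{dS87}. The $\mu$-invariants vanish \cite{Gil85,OV16}.

To specialize, form the same complex over the Iwasawa algebra of the $\Z_3^2$-extension, with coefficients in the normalization of $\cO$. It is again given by a square matrix. The cokernel of its transpose differs from the dual of the $\p$-ramified Selmer group by local terms at $\pb$ and at $\mathfrak f$, and these are pseudo-null. Its determinant is thus a unit times the $3$-adic $L$-function, and determinants commute with specialization.

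\subsection{The choice of the Hecke character}\label{sec:choice}

Let $\alpha\colon G_K\to\Z_3$ be a surjection cutting out the anticyclotomic extension. We scale it so that
\begin{equation}\label{inertia}
\alpha(x,y)=3^{k(K)}\log(x/y)/\log4\qquad\text{for }(x,y)\in\cO_{K,\p}^\times\times\cO_{K,\pb}^\times.
\end{equation}

\begin{lemma}\label{fields}
For $t\geq1$, the prime $3$ splits in $K=\Q\bigl(\sqrt{9-2^{3^t+2}}\bigr)$, and $k(K)\geq t$.
\end{lemma}

\begin{proof}
The roots $b,\bar b\in K$ of $x^2+3x+2^{3^t}$ lie in $\Z_3$ and are congruent to $2$ and $4$ modulo $9$. So $3$ splits and $\ord_3\log(b/\bar b)=1$. The roots are coprime, so $(b)$ is the $3^t$-th power of an ideal. By reciprocity, $3^t$ divides $\alpha(b,\bar b)$, which has valuation $k(K)$ by \eqref{inertia}.
\end{proof}

Let $s=s(\eps/2)$. Assume that $k:=k(K)-\ord_3(n)$ is at least $s+1$. This is the hypothesis on $K$ in both theorems. Write $n=3^{\ord_3(n)}n'$ and put $u=4^{n'/2}$, a topological generator of $1+3\Z_3$. Let $\zeta$ be a root of unity of order $3^{s+1}$, let $\theta^{3^k}=u$, and put $\cO=\Z_3[\zeta,\theta]$.

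The cubic field $\Q_3(u^{1/3})$ is not Galois over $\Q_3$, so $u$ is not a cube in $\Q_3(\zeta)$. Hence $x^{3^k}-u$ is irreducible over that field. With $X=\zeta-1$ and $Y=\theta-1$ we get
\begin{equation}\label{ring}
R:=\cO/3\cO=\F_3[X,Y]\big/\bigl(X^{2\cdot3^s},Y^{3^k}\bigr).
\end{equation}

Choose successively distinct primes $\ell_i\equiv1\pmod{3^{s+1}}$, split in $K$, and surjections $\nu_i\colon(\Z/\ell_i)^\times\to\Z/3^{s+1}$, for $0\leq i<s$, such that:
\begin{enumerate}
\item[(a)] $\ord_3\alpha(\Frob_w)=i$ for $w\mid\ell_i$;
\item[(b)] $\nu_j(\ell_i)=0$ for $j<i$;
\item[(c)] no prime divisor of $6d_K$ is a cube modulo $\ell_0$.
\end{enumerate}
Chebotarev's theorem allows this. Indeed, the anticyclotomic tower is linearly disjoint from $K\Q^{\mathrm{ab}}$ over $K$. The Kummer extension in (c) is independent of both, since $G_K$ acts on its Galois group through $\omega$.

Regard $\nu=\sum_i3^i\nu_i$ as a character of $G_K$, and define
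\[
\hat\lambda=\zeta^{\nu}\,\theta^{\alpha}\,\langle\kappa\rangle^{n/2}\colon G_K\to\cO^\times.
\]
By \eqref{inertia}, $\hat\lambda(x,y)=x^n$ for $(x,y)$ near $1$. So $\hat\lambda$ comes from an algebraic Hecke character $\lambda$ with $\lambda_\infty(z)=z^n$. Put $\lambda_j=\lambda|\cdot|^{-j}$. Modulo $3$ we have
\begin{equation}\label{mod3}
\hat\lambda_j\eta=\xi\cdot(1+X)^\nu(1+Y)^\alpha,\qquad\xi=\eta\omega^j.
\end{equation}

For $w\mid\ell_i$, choose $\tau_w$ with $\nu(\tau_w)=3^i$. By (b) we can choose $\phi_w$ with $\nu(\phi_w)=0$. If $w\in A$, then on the module \eqref{mod3} we have, by (a),
\begin{equation}\label{local}
\tau_w-1=X^{3^i},\qquad\phi_w-1=\pm Y^{3^i}+(\text{terms of higher degree}).
\end{equation}
By (c), $\nu(\Frob_w)$ is a unit for every $w\mid6d_K$.

\subsection{Proof of Theorem \ref{thmB}}

Let $T$ be the free $R$-module of rank one given by \eqref{mod3}, and let $C=C(\hat\lambda_j\eta)\otimes^{\mathbf L}R$.

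\emph{The places above $3$.} Let $w\mid3$. In $R$, the character $(1+X)^\nu(1+Y)^\alpha$ is unramified at $w$. It sends Frobenius to $1+\delta_w$, where $\delta_w$ has a nonzero linear term. The maximal pro-$3$ quotient of $G_{\Q_3}$ is free on a Frobenius element and an element of inertia. This and local duality give
\[
\RG(K_w,T)\simeq R[-1]\oplus
\begin{cases}
[R\xrightarrow{\delta_w}R]\text{ in degrees }0,1&\text{if }\xi_w=1,\\
[R\xrightarrow{\delta_w}R]\text{ in degrees }1,2&\text{if }\xi_w=\omega,\\
0&\text{otherwise.}
\end{cases}
\]
Fix such a decomposition for each pair $(w,\xi_w)$.

Let $C'$ be the Selmer complex with the following local conditions above $3$, and no condition at the other primes of $\Sigma$. At $\pb$ we take the summand in degrees $0,1$, or zero if it is absent. At $\p$ we take that summand together with $R[-1]$. Then $C$ is obtained from $C'$ by extensions with at most two complexes $[R\xrightarrow{\delta_w}R]$ in degrees $1,2$.

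After reduction to $\F_3$, these local conditions contain all of $\rH^0$ and none of $\rH^2$. In degree $1$ they give subspaces $L_w$ satisfying \eqref{dims}. Use these $L_w$ in Section~\ref{sec:change}. Twisting by $\omega$ does not change the conductor away from $3$. So by Proposition~\ref{core}, for a set of $\eta$ of lower density at least $1-\eps$, each of $\xi=\eta$ and $\xi=\eta\omega$ has a set $I_0\subset A_1$ with $\Sel(\xi,I_0)=0$. Fix such an $\eta$.

\emph{A matrix for $C'$.} By \eqref{GW}, $\Sel^*(\xi,I_0)=0$. The dual Selmer group with strict conditions at $A$ therefore vanishes. At the primes of $\Sigma$ outside $A\cup\{\p,\pb\}$, the module $\xi$ has no cohomology. So Poitou--Tate duality gives an isomorphism
\begin{equation}\label{H2}
\rH^2(C'\otimes^{\mathbf L}\F_3)\xrightarrow{\ \sim\ }\bigoplus_{w\in A}\rH^2(K_w,\xi)=\F_3^A.
\end{equation}
The only other nonzero cohomology group is $\rH^1$. It is the Selmer group $V_A$ with no condition at $A$, and it has dimension $\#A$. Hence $C'\simeq[R^A\to R^A]$, with a differential that vanishes modulo $(X,Y)$.

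For $w\in A$, the tame presentation of the local Galois group represents $\RG(K_w,T)$ by a complex $R\to R^2\to R$. Its second map is
\[
(x,y)\mapsto(1-\tau_w)x+(\phi_w-1)y.
\]
Here we use that $1+\tau_w+\dots+\tau_w^{\ell_i-1}$ acts as $1$.

Represent localization at $A$ by a map of complexes. By \eqref{H2} it is an isomorphism in degree $2$. So in a suitable basis, the differential of $C'$ has the rows
\[
(1-\tau_w)x_w+(\phi_w-1)y_w\qquad(w\in A),
\]
where the linear forms $x_w$ and $y_w$ reduce to $c\mapsto c(\phi_w)$ and $c\mapsto c(\tau_w)$ on $V_A$.

\emph{The determinant.} Expanding along the rows gives
\[
\det C'=\sum_{I\subset A}m_I\prod_{w\in I}(1-\tau_w)\prod_{w\in A\setminus I}(\phi_w-1),
\]
where $m_I\in R$ is a unit if and only if $\Sel(\xi,I)=0$. Put $e(I)=\sum_{w\in I}3^{i(w)}$. By \eqref{local}, $\det C'$ has no term of degree less than $e(A)$, and its part of degree $e(A)$ is
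\[
\sum_{I\subset A}\pm\bar m_I\,X^{e(I)}Y^{e(A)-e(I)}.
\]

The $i$-th digit of $e(I)$ in base $3$ is the number of places of $I$ above $\ell_i$. Since $I_0\subset A_1$, no other subset of $A$ has the same digits as $I_0$. So this form is nonzero.

Multiplying by at most two factors $\delta_w$, we find that $\det C$ has a nonzero leading form of degree at most $e(A)+2\leq3^s+1$. By \eqref{ring}, $\det C\neq0$ in $R$. In other words, $D(\hat\lambda_j\eta)\notin3\cO$. The ideal $3\cO$ is open in the fraction field of $\cO$, so $\ord_3D(\hat\lambda_j\eta)$ is bounded in terms of $\cO$ alone. Theorem~\ref{IMC} finishes the proof. \qed

\section{$L$-values as operators on a definite unitary group}\label{sec:op}

\subsection{The operators}

Let $G=\{g\in\mathrm{Res}_{K/\Q}\GL_n:g^*g=1\}$, and let $S$ be the set of primes dividing $6d_K$. Identify $G(\Q_3)$ with $\GL_n(K_\p)=\GL_n(\Q_3)$, and put $G_0=\GL_n(\Z_3)$. Fix a compact open subgroup $U=\prod_{v\neq3}U_v$ with $U_v=G(\Z_v)$ outside $S$. Take it so small that $G_0$ acts freely on
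\[
\cX=G(\Q)\backslash G(\A_f)/U=\coprod_jx_jG_0.
\]
By weak approximation we may assume that each $x_j$ has trivial component at $3$. We give $G(\R)$, $G_0$ and each $U_v$ volume $1$. Let $\cC$ be the Banach space of continuous functions $\cX\to\CC_3$.

Let $(\rho,W)$ be an irreducible algebraic representation of $\GL_n$ over $\Qb$. Let $F\colon G(\A_f)/U\to W$ be locally constant, with $F(\gamma x)=\rho(\gamma)F(x)$ for $\gamma\in G(\Q)$. Each $l\in W^\vee$ gives an element of $\cC$ and a complex automorphic form:
\begin{equation}\label{avatar}
x\mapsto l\bigl(\rho(x_3)^{-1}F(x)\bigr),\qquad x\mapsto l\bigl(\rho(x_\infty)^{-1}F(x_f)\bigr).
\end{equation}
We say that the first \emph{belongs to} an automorphic representation $\sigma$ if the second does.

Let $L^S(s,\sigma,\chi)$ be the partial standard $L$-function of $\sigma^\vee$ twisted by a Hecke character $\chi$. At $v=w\bar w$, with $G(\Q_v)=\GL_n(K_w)$, its factor is $L(s,\sigma_v^\vee\otimes\chi_w)L(s,\sigma_v\otimes\chi_{\bar w})$. Put
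\[
\Lambda(s,\sigma,\chi)=L^S(s,\sigma,\chi)\big/\gamma(s,\sigma_3^\vee\otimes\chi_\p).
\]

\begin{theorem}\label{operator}
There is $c\in\Qb^\times$ with the following property. For every Hecke character $\chi$ with $\chi_\infty(z)=(z/|z|)^n$ there is an operator $Z_\chi$ on $\cC$, of norm at most $1$, such that:
\begin{enumerate}
\item[(i)] the $Z_\chi$ commute with each other, with $G(\Q_3)$, and with the Hecke operators outside $S$;
\item[(ii)] $Z_\chi$ acts on constants by $c\,\pi^{n(n-1)/2}\,\Omega^{-n^2}\Lambda(\frac12,\mathbf1,\chi)$;
\item[(iii)] if $\rho$ is a polynomial representation, $\sigma_3$ is unramified and $\Lambda(\frac12,\sigma,\chi)=0$, then $Z_\chi$ kills the vectors belonging to $\sigma$.
\end{enumerate}
\end{theorem}

The construction follows \cite{Eis15,EW16,EHLS}. We go through it because we need a bound that is uniform in $\chi$ and in the level at $3$, with no Euler factor lost at the conductor of $\chi$.

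\subsection{The doubling integral}

Put $\delta=\sqrt{d_K}$, with positive imaginary part. In blocks of size $n$, let
\[
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad Q=\begin{pmatrix}\delta&-\delta\\1&1\end{pmatrix},\qquad\mathbf n(X)=\begin{pmatrix}1&X\\0&1\end{pmatrix}.
\]
Let $H=\{h:h^*Jh=J\}$, with upper triangular Siegel parabolic $P$ and Levi subgroup $M$. Embed $G\times G$ in $H$ by $\iota(g_1,g_2)=Q\diag(g_1,g_2)Q^{-1}$. Then $\iota(g,g)=\diag(g,g)$.

The group $\iota(G(\R)\times G(\R))$ fixes the point $Z_0=\delta\cdot1_n$ of the Hermitian upper half space. The automorphy factor $\mathbf j\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)=\det(cZ_0+d)$ equals $\det g_1$ on it. Identify $H(\Q_3)$ with $\GL_{2n}(K_\p)$, and put $\Upsilon=QJ^{-1}\in\GL_{2n}(\Z_3)$.

We consider sections $f=\otimes f_v$ with
\[
f\left(\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)h\right)=\chi(\det d)^{-1}|\det d|_K^{-s-n/2}f(h),
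\]
and their Eisenstein series $E(h,s)$, which are holomorphic at $s=0$. As $G$ is anisotropic, $H(\Q)$ is the disjoint union of the cosets $P(\Q)\iota(1,\gamma)$ for $\gamma\in G(\Q)$. So for $\varphi\in\sigma^U$ and $\mathrm{Re}(s)$ large,
\begin{equation}\label{unfold}
\chi(\det y)\int_{[G]}E(\iota(y,x)\Upsilon,s)\varphi(x)\,dx=\int_{G(\A)}f(\iota(1,g)\Upsilon)\varphi(yg)\,dg.
\end{equation}
We now choose the $f_v$ and record the local factors of the right side.

\begin{enumerate}
\item At infinity take $f_\infty=\mathbf j^{-n}|\mathbf j|^{-2s}$. Then $f_\infty(\iota(1,g))=1$.

\item If $v\notin S$ and $\chi$ is unramified above $v$, take the spherical section. The local factor is $L_v(s+\frac12,\sigma,\chi)/d_v(s)$ by \cite{GPSR,Li92}, where
\[
d_v(s)=\prod_{j=1}^nL_v\bigl(2s+j,\chi|_{\A^\times}\epsilon_{K/\Q}^{n-j}\bigr).
\]
Let $d(s)$ be the product of the $d_v(s)$ over these $v$. It is holomorphic at $0$, since the character in the factor $j=1$ is odd.

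\item Suppose that $v\in S\setminus\{3\}$, or that $v\notin S$ and $\chi$ is ramified at every place above $v$. Take $f_v$ supported on the open set $P(\Q_v)\iota(1,U_v)$ and equal to $1$ on $\iota(1,U_v)$. The local factor is $1$.

\item Suppose that $v=w\bar w\notin S$ and that $\chi$ is ramified at $w$ only. On $H(\Q_v)=\GL_{2n}(K_w)$ take
\[
f_v(h)=\chi_{\bar w}(\det h)|\det h|^{s+\frac n2}\int_{\GL_n(\Q_v)}\Psi((0,t)hQ)\,(\chi_w\chi_{\bar w})(\det t)|\det t|^{2s+n}\,dt.
\]
Here $\Psi(t,t')=\chi_w(\det t)^{-1}$ on $\GL_n(\Z_v)\times\mathrm M_n(\Z_v)$, and $\Psi=0$ elsewhere. Then $f_v(\iota(1,g))$ equals $\chi_{\bar w}(\det g)|\det g|^{s+n/2}$ for integral $g$ and vanishes otherwise. The local factor is $L(s+\frac12,\sigma_v\otimes\chi_{\bar w})=L_v(s+\frac12,\sigma,\chi)$.

\item At $3$, let $\Phi$ be a locally constant function on $G_0$, extended by zero to $\mathrm M_n(\Q_3)$. With $\mathbf e$ the standard additive character, put $\check\Phi(X)=\int\Phi(\beta)\mathbf e(\tr\beta X)\,d\beta$. Take $f_3$ supported on the big cell, with $f_3(J\mathbf n(X))=\check\Phi(X)$. We have
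\[
\iota(1,g)\Upsilon=\begin{pmatrix}\delta g&\delta\\-g&1\end{pmatrix}=\begin{pmatrix}-2\delta&\delta g\\0&-g\end{pmatrix}J\,\mathbf n(-g^{-1}).
\]
So, up to a root of unity depending only on $\chi$, the local operator is
\[
\int_{\GL_n(\Q_3)}\check\Phi(-g)\chi_\p(\det g)|\det g|^{s+n/2}\sigma_3(g^{-1})\,dg.
\]
We rescale $f_3$ to remove this root of unity. By the functional equation of \cite{GJ72}, the operator equals $\gamma(s+\frac12,\sigma_3^\vee\otimes\chi_\p)^{-1}T_\Phi$, where
\[
T_\Phi\varphi(y)=\int_{G_0}\Phi(g)\chi_\p(\det g)^{-1}\varphi(yg)\,dg.
\]
\end{enumerate}

Write $E_\Phi(h)=d(0)E(h,0)$. If $\sigma_\infty$ is trivial, \eqref{unfold} shows that $\Lambda(s,\sigma,\chi)$ is holomorphic at $\frac12$ and that
\begin{equation}\label{doubling}
\chi(\det y)\int_{[G]}E_\Phi(\iota(y,x)\Upsilon)\varphi(x)\,dx=\Lambda(\tfrac12,\sigma,\chi)\,T_\Phi\varphi(y).
\end{equation}
For arbitrary $\sigma_\infty$, we may replace $f_\infty$ by a Lie derivative. The right side then acquires an integral over the compact group $G(\R)$, which is entire in $s$. So the left side still vanishes whenever $\Lambda(\frac12,\sigma,\chi)=0$.

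\subsection{Fourier coefficients}

\begin{lemma}\label{fourier}
There is $c\in\Qb^\times$, independent of $\chi$ and $\Phi$, such that
\[
\mathcal E_\Phi=c\,\pi^{n(n-1)/2}(2\pi i)^{-n^2}E_\Phi
\]
corresponds to a holomorphic modular form of weight $n$ with the following property. At every $h\in H(\A_f^{(3)})$, its coefficient of index $\beta$ is $a(\beta,h)\Phi(\beta)$, where $a(\beta,h)\in\Qb$ is $3$-integral and independent of $\Phi$. Translating $h$ by $M(\Z_3)$ replaces $\Phi$ by a two-sided $G_0$-translate times a unit.
\end{lemma}

\begin{proof}
When $h_3\in P(\Q_3)$, only the big cell contributes to $E$. The coefficient of index $\beta$ is then a fixed algebraic constant times the product of the local integrals
\[
W_v=\int f_v(J\mathbf n(X)h_v)\mathbf e(-\tr\beta X)\,dX.
\]
For $h_3=1$ we have $W_3=\Phi(\beta)$, and a change of variable handles $h_3\in M(\Q_3)$. So only invertible $\beta$ occur.

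At $s=0$, the integral $W_\infty$ vanishes unless $\beta>0$. For $\beta>0$ it contributes $e^{2\pi i\tr\beta Z}$ times a fixed algebraic multiple of $(2\pi i)^{n^2}\pi^{-n(n-1)/2}$; see \cite[\S18]{Shi97}.

At a place of type (2), the Iwasawa decomposition reduces us to $h_v=1$, at the cost of a $3$-adic unit. Then $d_v(0)W_v$ is a polynomial over $\Z$ in $\chi_v(v)v^{-n}$, equal to $1$ for almost all $v$ \cite[Theorem 13.6]{Shi97}.

At a place of type (3) or (4), the nonzero values of $f_v$ at $s=0$ are algebraic $3$-adic units. As $\beta$ is invertible, $W_v$ is an integral over a large compact open subgroup \cite{Kar79}. It is thus a finite sum of such values times roots of unity, with coefficients in $\Z[1/v]$.

This proves the assertion on coefficients. It also proves holomorphy when $h_3\in P(\Q_3)$. The general case follows because $H(\Q)$ is dense in $H(\Q_3)$.
\end{proof}

\subsection{Proof of Theorem \ref{operator}}

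We use three facts about the Banach space $\mathcal V$ of functions on the Igusa tower of $H$, of any tame level. For the first see \cite[\S8.4]{Hid04}. For the other two see \cite{Eis12}, and also \cite{EW16,EHLS}.

\begin{enumerate}
\item[(F1)] Consider holomorphic forms with algebraic Fourier coefficients that are invariant under the matrices congruent to $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ modulo some power of $3$. They define elements of $\mathcal V$. The norm on $\mathcal V$ is the supremum of the norms of the $q$-expansion coefficients at all $h\in H(\A_f^{(3)})M(\Z_3)$.

\item[(F2)] A polynomial $\mathsf P$ on $\mathrm M_n$ gives an operator $\mathsf P(\partial)$ on $\mathcal V$, compatibly with the action of $M(\Z_3)$. At $h\in H(\A_f^{(3)})$ it multiplies the coefficient of index $\beta$ by $\mathsf P(\beta)$.

\item[(F3)] At an ordinary CM point, $\mathsf P(\partial)$ and the corresponding Maass--Shimura operator take the same algebraic value on a classical form, once each is divided by the appropriate CM periods.
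\end{enumerate}

\emph{The CM points.} Let $x,y\in G(\A_f^{(3)})$. The abelian variety attached to $(Z_0,h)$ is uniformized by sending a row vector $r\in K^{2n}$ with $rQ=(r_1,r_2)$ to $(r_1,\bar r_2)\in\CC^{2n}$. For $h=\iota(y,x)\Upsilon$, it is prime-to-$3$ isogenous to a product $A^+\times A^-$ of $n$-th powers of CM elliptic curves. The field $K$ acts on $\mathrm{Lie}\,A^+$ by the given embedding and on $\mathrm{Lie}\,A^-$ by its conjugate.

The multiplicative part at $\p$ is therefore $A^+[\p^\infty]$. The level structure at $\p$ is given by the rows of $(0,1)\Upsilon^{-1}=(1,0)Q^{-1}$, which form the standard basis of that part. So $(Z_0,h)$ is an ordinary CM point $[y,x]$ of the Igusa tower. Its period matrices are scalar and do not depend on $x$ or $y$.

The section $f_3$ is smooth and invariant under $\mathbf n(\mathrm M_n(\Z_3))$, so (F1) applies to $\mathcal E_\Phi$ when $\Phi$ has algebraic values. By Lemma~\ref{fourier}, $\|\mathcal E_\Phi\|\leq\|\Phi\|$. Hence $\Phi\mapsto\mathcal E_\Phi$ extends to all continuous $\Phi\colon G_0\to\CC_3$. By (F2), $\mathcal E_{\mathsf P\Phi}=\mathsf P(\partial)\mathcal E_\Phi$.

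Let $\mathcal E_\Phi[y,x]$ be the value at $[y,x]$, divided by the $n^2$-th power of the $3$-adic period, which is a unit. For locally constant algebraic $\Phi$, it equals $(2\pi i/\Omega)^{n^2}\mathcal E_\Phi(\iota(y,x)\Upsilon)$.

\emph{Parts (i) and (ii).} The locally constant functions on $\cX$ form the direct sum of the $\sigma^U$ with $\sigma_\infty$ trivial. Let $Z_\chi$ act on each summand by the scalar $c\,\pi^{n(n-1)/2}\Omega^{-n^2}\Lambda(\frac12,\sigma,\chi)$.

Apply \eqref{doubling} to the characteristic function of a small neighbourhood of $x_j$, divided by its volume. The operator $T_\Phi$ sends this to the function $x_jg^{-1}\mapsto\Phi(g)\chi_\p(\det g)^{-1}$, supported on $x_jG_0$. Summing over $j$, we obtain for every locally constant $\varphi$ and every $y\in G(\A_f^{(3)})$
\begin{equation}\label{kernel}
Z_\chi\varphi(y)=\chi(\det y)\sum_j\mathcal E_{\Phi_j}[y,x_j],\qquad\Phi_j(\beta)=\chi_\p(\det\beta)\,\varphi(x_j\beta^{-1}).
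\end{equation}
The number $\chi(\det y)$ is an algebraic $3$-adic unit, and $Z_\chi$ commutes with $G_0$. So $Z_\chi$ preserves $\Qb$-valued functions and has norm at most $1$. It extends to $\cC$, where (i), (ii) and \eqref{kernel} hold by continuity.

\emph{Part (iii).} The representation $\sigma_3$ is generated by its spherical vector, so we may take $F$ in \eqref{avatar} to be $G_0$-invariant. Since $l$ is arbitrary, it suffices to show that $Z_\chi\varphi(y)=0$ for $y\in G(\A_f^{(3)})$.

For $w\in W$ put $\mathsf P_w(\beta)=l(\rho(\beta)w)$, a homogeneous polynomial. Then $\Phi_j=\mathsf P_{F(x_j)}\Phi$ with $\Phi=\chi_\p\circ\det$.

Identify the linear form $\beta\mapsto\tr\beta\Xi$ with the holomorphic tangent vector $\Xi\in\mathrm M_n(\CC)$ at $Z_0$. A polynomial $\mathsf P$ then gives an element $\widetilde{\mathsf P}$ of the enveloping algebra of $H(\R)$, which is the Maass--Shimura operator in adelic terms. By \eqref{kernel} and (F3), it is enough to prove that
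\begin{equation}\label{sum}
\sum_j\bigl(\widetilde{\mathsf P}_{F(x_j)}E_\Phi\bigr)(\iota(y,x_j)\Upsilon)=0.
\end{equation}

For $g\in G(\R)$, the element $\iota(1,g)$ fixes $E_\Phi$ and acts on tangent vectors by $\Xi\mapsto g\Xi$. Therefore $\mathrm{Ad}(\iota(1,g))\widetilde{\mathsf P}_w=\widetilde{\mathsf P}_{\rho(g)w}$. Let $(w_a)$ and $(l_a)$ be dual bases of $W$ and $W^\vee$. For our $\Phi$, the function $f_3(\iota(1,g)\Upsilon)$ is right $G_0$-invariant. So the sum in \eqref{sum} equals
\[
\sum_a\int_{[G]}\bigl(\widetilde{\mathsf P}_{w_a}E_\Phi\bigr)(\iota(y,x)\Upsilon)\;l_a\bigl(\rho(x_\infty)^{-1}F(x_f)\bigr)\,dx.
\]
Each term vanishes, by the remark after \eqref{doubling}. \qed

\section{Deforming the constant function}\label{sec:deform}

\subsection{Families of finite slope}

Let $N_0$ and $T_0$ be the upper unipotent and diagonal subgroups of $G_0$. For $t=\diag(3^{a_i})$ with $a_1\geq\dots\geq a_n$, put
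\[
U_t\varphi(x)=\sum_{b\in N_0/tN_0t^{-1}}\varphi(xbt)\qquad(\varphi\in\cC^{N_0}).
\]
Let $\mathcal A$ be the ring generated by the $U_t$, the integral Hecke operators outside $S$, and all the $Z_\chi$. It is commutative, and its elements have norm at most $1$.

Let $\mu=(\mu_1\geq\dots\geq\mu_n)$ be a weight, and $W_\mu$ the representation of highest weight $\mu$. A \emph{refined form} of weight $\mu$ is an $\mathcal A$-eigenvector $\varphi\in\cC^{N_0}$ with nonzero $U_t$-eigenvalues which is classical of Iwahori level. By this we mean that it is the product of a highest weight vector of $W_\mu$ and an Iwahori-fixed vector, as in \eqref{avatar} with $\rho=W_\mu^\vee$ and with coefficients in $\CC_3$. Its \emph{slopes} $s_i$ are defined by requiring that the eigenvalue of $U_t$ have valuation $\sum a_is_i$. The constant function is a refined form of weight $0$.

\begin{lemma}\label{approx}
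Let $\varphi$ be a refined form of weight $\mu$, and let $N\geq1$. There is $C$ with the following property. If $\mu'\equiv\mu\pmod{2\cdot3^C}$ and all $\mu'_i-\mu'_{i+1}$ exceed $C$, then some refined form of weight $\mu'$ has the same slopes as $\varphi$ and the same $\mathcal A$-eigenvalues modulo $3^N$.
\end{lemma}

\begin{proof}
We use the families of \cite{Che04} and \cite[\S7.3]{BC09}. Over a small polydisc $\mathcal W$ around $\mu$ in weight space, the module of overconvergent forms consists of the $\cO(\mathcal W)$-valued functions on $\cX/N_0$ that are analytic of a fixed radius and transform under $T_0$ by the universal character. A $G_0$-equivariant operator of norm at most $1$ on $\cC$ preserves analytic vectors and does not increase their norm. So $\mathcal A$ acts on this module by uniformly bounded operators.

For strictly dominant $t$, the operator $U_t$ is compact. After shrinking $\mathcal W$, there is therefore an $\mathcal A$-stable direct summand, free of some finite rank $d$, whose fibre at $\mu$ contains $\varphi$.

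In a fixed basis, the matrices $a(\mu')$ for $a\in\mathcal A$ have uniformly bounded analytic entries. Let $z$ be the eigencharacter of $\varphi$. Regarding $\varphi$ as a constant vector, we get
\[
\|(a(\mu')-z(a))\varphi\|\leq c_1|\mu'-\mu|\qquad\text{for all }a\in\mathcal A.
\]
Let $z_1,\dots,z_m$, with $m\leq d$, be the eigencharacters in the fibre at $\mu'$. Suppose that for each $i$ there is $a_i\in\mathcal A$ with $|z_i(a_i)-z(a_i)|\geq3^{-N}$. The operator $\prod_i(a_i(\mu')-z_i(a_i))^d$ is zero. Applying it to $\varphi$ gives $3^{-Nd^2}\leq c_2|\mu'-\mu|$, with $c_2$ independent of the $a_i$.

So for $\mu'$ close to $\mu$, some $z_i$ is congruent to $z$ modulo $3^N$. Increasing $N$ if necessary, we may assume that it has the same slopes. For fixed slopes and large gaps in $\mu'$, the corresponding eigenvector is classical, by \cite[Proposition 7.3.5]{BC09}.
\end{proof}

\subsection{Forms with large monodromy}

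\begin{proposition}\label{big}
For every $N$ there are infinitely many automorphic representations $\sigma$ of $G$, with distinct weights up to translation, such that:
\begin{enumerate}
\item[(i)] $\sigma_3$ is unramified and $\rho=\sigma_\infty^\vee$ is polynomial;
\item[(ii)] the base change $\Pi_\sigma$ of $\sigma^\vee$ is cuspidal, and its $3$-adic monodromy group contains $\SL_n$;
\item[(iii)] $L(\frac12,\Pi_\sigma\otimes\chi)\neq0$ whenever $Z_\chi$ acts on constants by a scalar of valuation less than $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a dominant weight $\mu$ \emph{$C$-generic} if $|\sum b_i\mu_i|>C$ for all nonzero integer vectors $(b_i)$ with $|b_i|\leq C$. Every congruence class contains infinitely many $C$-generic weights with $\mu_1\leq0$, even up to translation. Below, $C$ is always taken large in terms of the data already chosen. Put $h_i(\mu)=\mu_i+\frac{n+1}2-i$.

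A refined form of weight $\mu$ and slopes $s_i$ generates a sum of representations $W_\mu\otimes\sigma_3$. Here $\sigma_3$ is a constituent of an unramified principal series whose parameters have valuations $s_i-h_i(\mu)$. If $\mu$ is generic with respect to the slopes, this principal series is irreducible. Each ordering of its parameters then gives a refined form in the same representation, with the same eigenvalues for the $Z_\chi$.

Apply Lemma~\ref{approx} to the constant function. This gives a refined form of generic weight $\mu'$ with slopes $s_i=n+1-2i$. Permute its parameters cyclically. The new slopes are
\[
s'_i=h_i(\mu')-h_{i+1}(\mu')+s_{i+1}\qquad(i\in\Z/n).
\]
By genericity,
\begin{equation}\label{partial}
\sum_{i\in I}s'_i\neq0\qquad\text{for }\emptyset\neq I\subsetneq\{1,\dots,n\}.
\end{equation}

Apply Lemma~\ref{approx} again. We obtain a refined form $\varphi$ of generic weight $\mu$, with $\mu_1\leq0$ and slopes $s'_i$. Its eigenvalues for the $Z_\chi$ agree modulo $3^N$ with those of the constant function. It is a combination of vectors belonging to representations $\sigma$ that have the same components at $3$, at infinity and outside $S$. These satisfy (i).

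The base change $\Pi_\sigma$ exists by \cite[Theorem A.1]{Shin}. As the weight is regular, it is an isobaric sum of conjugate self-dual cuspidal representations. By \cite{CH13} it has a $3$-adic Galois representation, whose restriction $r$ at $\p$ is crystalline. Up to a common sign and translation, $r$ has Hodge--Tate weights $-h_i(\mu)$ and Frobenius slopes $s'_i-h_i(\mu)$.

By weak admissibility, a proper nonzero subrepresentation of $r$ would give sets $I,I'$ of the same size, with $0<\#I<n$ and
\[
\sum_{i\in I}(s'_i-h_i(\mu))=-\sum_{i\in I'}h_i(\mu).
\]
Genericity forces $I=I'$, which contradicts \eqref{partial}. So $r$ is irreducible and $\Pi_\sigma$ is cuspidal.

Let $\mathcal G$ be the identity component of the Zariski closure of the image of $r$. By Sen's theorem it contains the Hodge--Tate cocharacter, so $r|_{\mathcal G}$ is multiplicity free. If it were reducible, $r$ would be induced from a proper extension of $\Q_3$. That extension would be unramified, because $r$ is crystalline. Then $r$ would have a nontrivial unramified self-twist of finite order, which is impossible because its slopes are distinct. Hence $\mathcal G$ is irreducible.

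Up to conjugacy, $\GL_n$ has only finitely many connected irreducible subgroups containing the scalars. Each proper one has rank less than $n$. The weights of any of its cocharacters therefore satisfy a nontrivial linear relation with bounded coefficients. Genericity excludes this, which proves (ii).

Finally, suppose that $L(\frac12,\Pi_\sigma\otimes\chi)=0$. The function $\Lambda(s,\sigma,\chi)$ is the product of the finite $L$-function $L(s,\Pi_\sigma\otimes\chi)$, an inverse $\epsilon$-factor, and inverses of local $L$-factors. So $\Lambda(\frac12,\sigma,\chi)=0$, and $Z_\chi\varphi=0$ by Theorem~\ref{operator}(iii). The eigenvalue of $Z_\chi$ on constants is then divisible by $3^N$. This proves (iii).
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

Let $\lambda$ be the character of Section~\ref{sec:choice}, and put $\chi=\lambda|\cdot|^{-n/2}$. It is unitary, with $\chi_\infty(z)=(z/|z|)^n$. The $L$- and $\gamma$-factors of the trivial representation are products of $n$ abelian factors, so
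\[
\Lambda(\tfrac12+s,\mathbf1,\chi\eta)=\prod_{j=0}^{n-1}\frac{L^S(s,\lambda_j\eta)}{\gamma(s,(\lambda_j\eta)_\p)}.
\]
The character $\lambda_j$ has $(a,b)=(n-j,j)$. By Theorem~\ref{operator}(ii), $Z_{\chi\eta}$ therefore acts on constants by
\[
c'\prod_{j=0}^{n-1}\Bigl(\cL(\lambda_j\eta)\prod_{w\mid2d_K}L_w(0,\lambda_j\eta)^{-1}\Bigr),
\]
with $c'\in\Qb^\times$ independent of $\eta$.

The inverse Euler factors take finitely many values as $\eta$ varies. None of them is zero, by \eqref{mod3}, because $\nu(\Frob_w)$ is a unit for $w\mid2d_K$. By Theorem~\ref{thmB}, there is thus an $N$ such that this eigenvalue has valuation less than $N$ for a set of $\eta$ of lower density at least $1-\eps$.

Apply Proposition~\ref{big} with this $N$. The representations $\Pi=\Pi_\sigma\otimes\chi$ have all the required properties. \qed

\end{document}
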